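# Local minimizers of the Möbius energy in every knot class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every tame knot class contains real analytic local minimizers of O'Hara's Möbius energy, with arbitrarily large energy and in arbitrarily deep energy wells. In particular, every composite knot class contains infinitely many critical knots, and there are unknots that no energy-decreasing deformation can untangle. No symmetry is assumed.

The knots follow a fine net in the three-sphere, whose own potential puts it under tension. Topologically the net can be unravelled from one free loop, but this loop is held in place by repulsion.

## 1. Introduction

### 1.1. Motivation

The Möbius energy of a closed curve,
$$E(\gamma)=\iint\Big(\frac1{|\gamma(s)-\gamma(t)|^2}-\frac1{d_\gamma(s,t)^2}\Big)|\gamma'(s)||\gamma'(t)|\,ds\,dt,$$
was introduced by O'Hara [17] in order to find good representatives of knot classes. Its scale invariance allows knotted arcs to shrink to points, so even the existence of critical knots is delicate. Freedman, He and Wang overcame this for prime knots by using Möbius invariance.

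**Theorem A** (Minimizers in prime classes [10, Theorem 4.3]). *Every tame prime knot class contains a minimizer of $E$.*

Kim and Kusner [15] found critical torus knots by symmetry. Blatt, Gilsbach, Reiter and von der Mosel developed a compactness theory that covers rotationally symmetric prime knots in general.

**Theorem B** (Symmetric critical prime knots [4, Theorem 1.6]). *If a prime knot class contains a $p$-rotationally symmetric knot of finite energy, then it contains a critical knot with that symmetry. Every nontrivial torus knot class contains at least two critical knots.*

These results leave two basic questions open. The first is whether composite classes contain critical knots at all. In the experiments of Kusner and Sullivan [16] the summands pull tight, which led them to conjecture that these classes contain no absolute minimizers.

The second was asked in [10]: is the round circle the only critical unknot? If so, one could hope to untangle all unknots by a gradient flow and to reprove Hatcher's theorem [12] in this way. The experiments in [9, 16] untangle very complicated unknots, whereas Kauffman [14] conjectured that some unknots get stuck under self-repulsion. Non-minimal local minima are known in every knot class for some discrete complexities, such as width [20] and the length of lattice polygons [19].

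### 1.2. Stable knots in arbitrary knot classes

We answer both questions.

**Theorem 1.1** (Local minimizers in every knot class). *Let $\mathcal K$ be a tame ambient isotopy class of knots in $\mathbb R^3$, and let $N>0$. There is a real analytic knot $\gamma\in\mathcal K$ with $E(\gamma)>N$ and the following properties.*

1. *There is $\varepsilon>0$ such that $E(\eta)\ge E(\gamma)$ for every smooth knot $\eta\in\mathcal K$ with $\|\eta-\gamma\|_{L^\infty}<\varepsilon$.*
2. *Every $C^2$-continuous path of knots from $\gamma$ to a knot of smaller energy contains a knot of energy greater than $E(\gamma)+N$.*

**Corollary 1.2** (Critical composite knots). *Every tame knot class, prime or not, contains infinitely many Möbius-inequivalent stable critical knots.*

**Corollary 1.3** (Stuck unknots). *There are infinitely many Möbius-inequivalent locally minimizing unknots. None of them can be deformed into a round circle by a smooth isotopy along which $E$ does not increase.*

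The Kusner–Sullivan conjecture on *absolute* minimizers is not decided here.

### 1.3. Strategy and outline of the paper

A knot of large length $m$ that fills $\mathbb S^3$ evenly generates an almost constant potential $m$. On small scales, $E$ then behaves like $2m$ times length. In Section 3 we construct a fine weighted net that is stationary for length, and in Section 4 we show that it is rigid.

In Section 5 we attach a long band to a knot of type $\mathcal K$ and run it through the net, hooking it to itself at every vertex. The band ends in a disc, so the knot type does not change. The boundary of this disc wants to contract. To prevent that, we let it zigzag over and under many Y-shaped junctions, called *gates*. Each gate has a shallow potential well that can hold a slight bend, and together they hold a full U-turn.

We minimize $E$ among knots that stay close to this picture. The main task, carried out in Section 7, is to show that none of the constraints is active. A competitor may contain microscopic tangles about which nothing is known. The substitution of Section 6 avoids analysing them: it shrinks them by Möbius transformations, which preserves both their topology and their energy. In Section 8 we pass to the limit, using the harmonic substitution of [4].

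## 2. Preliminaries

We use the following known facts.

* **(F1)** An arclength parametrized curve of finite energy is bilipschitz, with a constant depending only on $E$ [18]. It satisfies $\lfloor\gamma'\rfloor_{1/2,2}^2\le CE(\gamma)$; see [2] and [11, Theorem 3.2]. The energy is lower semicontinuous under uniform convergence [10, Lemma 4.2].
* **(F2)** The mollifications of an immersed embedded curve in $W^{3/2,2}\cap W^{1,\infty}$ converge to it in $W^{3/2,2}$ and in energy; see [3] and [5, Theorem 3.1].
* **(F3)** $E$ is differentiable on such curves, and arclength parametrized critical points are real analytic [6, 7].
* **(F4)** By the cosine formula of Doyle and Schramm (see [16]),
$$E=4+\iint j\,ds\,dt,\qquad j=\frac{1-\cos\theta}{|x-y|^2}=\frac1{|x-y|^2}-\partial_s\partial_t\log|x-y|\ \ge0 .$$
Here $x=\gamma(s)$, $y=\gamma(t)$, and $\theta$ is the angle between the two circles through $x,y$ that are tangent to $\gamma$ at $x$ and at $y$. The measure $j\,ds\,dt$ is Möbius invariant.

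By stereographic projection we may work in the unit quaternions $\mathbb S^3\subset\mathbb R^4$, with normalized volume $dx$. The *chart* at a point is the stereographic chart centred there, isometric at the centre, with axes given by a left-invariant frame. Within distance $r$ of the centre it changes lengths by a factor $1+O(r^2)$. We write $\mathscr L$ for length and identify curves with their arclength measures.

Everything depends on one parameter $\rho\to0$. Put
$$\Lambda=\lceil\log(1/\rho)\rceil,\quad \delta=\rho^{1/100},\quad k=\delta^{-4},\quad m=k\rho^{-2},\quad \tau=\delta^5\rho,$$
$$K=4\Lambda^2,\quad \beta=\Lambda^{-15},\quad M=\beta^{-2}.$$
We write $a\lesssim b$ for $a\le Cb$, and $a\prec b$ for $a\le\Lambda^Cb$, with $C$ independent of $\rho$.

Let $G(x,y)=(|x-y|^2+\rho)^{-1}$ and $Q(\mu)=\iint G\,d\mu\,d\mu$. On spherical harmonics of degree $l$, the kernel $G$ has an eigenvalue $c_l>0$, and $c_l\to1/(l+1)$ as $\rho\to0$. Subtract from $j$ the function $G-\frac12\partial_s\partial_t\log(|x-y|^2+\rho)$, whose integral is $Q(\gamma)$. This gives
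$$E(\gamma)=4+Q(\gamma)+\iint_{|x-y|^2<\rho}j+\iint j_1,\qquad |j_1|\lesssim\frac{\rho}{(|x-y|^2+\rho)^2},\tag{2.1}$$
where $j_1$ depends only on the two points and their tangents.

## 3. A balanced net with gates

### 3.1. The potential well of a gate

Let $Y_1,Y_2,Y_3\subset\mathbb R^3$ be the rays from $0$ in the directions $\mathbf e_1$ and $-\frac12\mathbf e_1\pm\frac{\sqrt3}2\mathbf e_2$. Consider the line through $(u,0,z)$ parallel to $\mathbf e_2$, where $z>0$, and put $r=\sqrt{u^2+z^2}$.

The integral of $|x-y|^{-2}$ over this line is $\pi$ divided by the distance of $y$ from the line. Integrating over the three rays, truncated far away, gives
$$-\pi\log(r-u)-4\pi\log(r+u)\tag{3.1}$$
up to a constant independent of $(u,z)$. We add a uniform force and define
$$\Psi(u,z)=u\sin\varphi+z\cos\varphi-\log(r-u)-4\log(r+u).$$

**Lemma 3.1** (Potential well). *For small $\varphi>0$, the function $\Psi$ has a strict local minimum at a point $(u_0,z_0)$ with $u_0,z_0>0$ and $z_0/u_0=O(\varphi)$.*

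*Proof.* In polar coordinates,
$$\Psi=r\sin(\theta+\varphi)-5\log r-\log(1-\cos\theta)-4\log(1+\cos\theta).$$
This is strictly convex in $r$, with its minimum at $r=5/\sin(\theta+\varphi)$. Insert this value and put $\theta=\varphi t$. Up to constants, the result converges locally smoothly to $5\log(1+t)-2\log t$ as $\varphi\to0$. That function has a nondegenerate minimum at $t=2/3$. ∎

Fix such a $\varphi$, let $q_0=(u_0,0,z_0)$, and define
$$C_l(\omega)=\{\operatorname{dist}(x,Y_l)\le\omega(1+|x|)\},\qquad T(\omega)=\{\operatorname{dist}(x,q_0+\mathbb R\mathbf e_2)\le\omega(1+|x_2|)\}.$$
These sets are star-shaped about $0$ and $q_0$, respectively. We fix a sufficiently small $\omega>0$. In particular, each $x\in T(\sqrt\omega)$ has distance $\gtrsim1+|x|$ from the sets $C_l(\sqrt\omega)$, and $(u_0,z_0)$ is the only minimizer of $\Psi$ within distance $\sqrt\omega$.

### 3.2. The graph

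We work in gnomonic coordinates near a point of $\mathbb S^3$, so that great circles are straight lines. Let $a_0=(-\rho,0,0)$. Take the horizontal circle about $0$ of radius $\rho\Lambda^{-C_0}$, with $C_0$ chosen below. The two tangents from $a_0$ divide it into two arcs. Place $M$ equally spaced points on the longer arc, including its endpoints, and let $\ell_0$ be their spacing. Move them alternately up and down by $\beta\ell_0$.

The resulting points $x_g$ are the *gates*. The closed polygon through $a_0$ and the gates is the *loop*.

At a gate, let $\mathbf n$ be the horizontal outward normal of the circle, and let $\mathbf v$ be the vertical unit vector along which the gate was moved. The two unit vectors from $x_g$ to its neighbours on the loop have sum
$$t_g=-\beta_g(\mathbf v+o(1)),\qquad\beta_g\asymp\beta.\tag{3.2}$$
The frame of the gate consists of $\mathbf e_1=\mathbf n\cos\varphi+\mathbf v\sin\varphi$, the horizontal tangent $\mathbf e_2$, and $\mathbf e_3=-\mathbf n\sin\varphi+\mathbf v\cos\varphi$. We transport it by left translation when the gate moves. Put
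$$L_g=\frac{\pi K}{m\beta_g}\le\rho^2 .$$
The point $L_gq_0$ in the chart at the gate is its *window*.

From each gate we draw three segments, the *legs*, whose directions $u_1,u_2,u_3$ are $o(1)$-close to those of $Y_1,Y_2,Y_3$. We number all legs and give the $l$-th one length $100l\rho$. Finally we choose a $\rho/\Lambda$-separated, $10\rho/\Lambda$-dense set $X=\{x_i\}\subset\mathbb S^3$ of *nodes*, containing $a_0$ and the far ends of the legs. Nodes at distance at most $30\rho$ are joined by *net edges*.

The graph $\mathcal N$ consists of the net edges, the legs and the sides of the loop.

**Lemma 3.2** (General position). *These choices can be made so that the following hold, with $\sigma$ a fixed negative power of $\Lambda$.*

1. *At each gate, $K(u_1+u_2+u_3)+t_g=0$.*
2. *Edges without a common vertex are at distance at least $\sigma\rho$, and so are non-incident vertices and edges. Edges with a common vertex make an angle of at least $\sigma$, and at nodes of at most $\pi-\sigma$.*
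3. *Net edges meet the convex hull of the loop at most in $a_0$.*

*Proof.* Treat the gates one at a time. Rotate the three ideal directions by a random rotation of size at most $1/\Lambda$. By the implicit function theorem, a correction of $C^1$-size $O(\beta)$ gives (1). Each direction then has density $\lesssim\Lambda^2$ on a cap of radius $O(1/\Lambda)$.

Legs have slope $\gtrsim1$, whereas chords of the loop have slope $O(\beta)$. So with positive probability
$$|\det(x_g-x_{g'},u,u')|\ge\frac{|x_g-x_{g'}|}{\Lambda^2M}$$
for every leg $u$ at $g$ and every earlier leg $u'$ at a gate $g'$. This separates the legs from one another, in both position and direction. Their slope separates them from the loop.

Choose the remaining nodes one at a time, in prescribed balls of radius $\rho/\Lambda$. Call the lines of the legs and the line through $a_0$ and $0$ *special*. Each new node is chosen to avoid the planes spanned by three earlier nodes within distance $100\rho$. It also avoids the planes spanned by one such node and a special line, as well as the lines occurring in these configurations.

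There are $\prec1$ such conditions, so they can be met with a margin $\succ\rho$. This separates net edges from one another and from the special lines, with margins independent of $C_0$. Taking $C_0$ large gives (2) and (3). ∎

### 3.3. The weights

Let $\pi_X:\mathbb S^3\to X$ be the nearest point map. For a net edge $e$, let $\ell_e$ be its chord length and $x_e$ its midpoint. We identify $\mathbb R^3$ with the imaginary quaternions.

**Lemma 3.3** (Balanced isotropic weights). *There are weights $0\le w_e\lesssim\rho^2$ on the net edges, vanishing if $\ell_e<\rho/2$, with the following properties.*

1. *The vector $\sum_jw_{ij}(x_j-x_i)/\ell_{ij}$ is parallel to $x_i$.*
2. *The point masses $w_e\ell_e$ at $x_e$ arise from $(1+O(\rho^2))\,dx$ by moving mass over distances $O(\rho)$.*
3. *There are rotation-invariant measures $\nu,\nu'$ of bounded mass on $\{\rho\le|z|\le25\rho\}$ such that, for every symmetric function $F$ of two nodes,*
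$$\sum_ew_e\ell_eF(e)=\iint\tilde F\,d\nu\,dx+o(1)\iint|\tilde F|\,d\nu'\,dx,\qquad\tilde F=F(\pi_Xx,\pi_X(xe^z)).$$
*Moreover, $\nu$ has mass $1+o(1)$, and $\nu\gtrsim\rho^{-3}dz$ on $\{\rho\le|z|\le2\rho\}$.*

*Proof.* We average the classical equilibrium stresses given by polar polytopes; compare [13].

Let $S\subset\mathbb S^3$ be $\rho/2$-separated and $11\rho$-dense. The polytope $\{p:\langle p,a\rangle\le1\text{ for all }a\in S\}$ has a facet $F_a$ in the tangent plane at each $a\in S$. This facet projects radially onto the Voronoi cell of $a$. For $a,b\in S$ at spherical distance $d$, put
$$w^S_{ab}=\frac{\operatorname{area}(F_a\cap F_b)}{6\pi^2\cos(d/2)} .$$
The divergence theorem on $F_a$, applied to constant fields, gives (1) for $w^S$. Applied to the position field, it gives $\frac12\sum_bw^S_{ab}|a-b|=\operatorname{vol}(F_a)/2\pi^2$, and hence (2).

Let $P$ be a maximal $10\rho$-separated set, and put $P_t=P\cup Pe^{t\mathbf i}$. Define $w$ as the average of $w^S$ over $S=\pi_X(OP_t)$, where $O\in SO(4)$ and $t\in[\rho,2\rho]$ are uniformly distributed. Properties (1) and (2) survive averaging.

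After rescaling by $\rho^{-1}$, the face areas depend uniformly continuously on such separated, dense configurations. Thus applying $\pi_X$ changes each weight by $o(\rho^2)$. Without $\pi_X$ the average is $SO(4)$-invariant, which gives (3). The lower bound on $\nu$ holds because $a$ and $ae^{t\mathbf i}$ always share a face of area $\gtrsim\rho^2$. ∎

By (3), no edge carries more than a fraction $o(1)$ of the weight at a node. Also, every cone of aperture $1/10$ at a node contains an edge with $w_e\succ\rho^2$.

## 4. Rigidity of the net

A map $f:X\to\mathbb R^3$ moves the nodes to $y_i=x_ie^{f_i}$. We identify $f$ with $f\circ\pi_X$, and write $\bar f$ for its mollification at scale $\rho$. For a net edge $e=ij$, let $\xi_e$ be the unit vector in the direction of $\log(x_i^{-1}x_j)$. Define
$$\|f\|_*=\max_i|f_i|+\max_{e=ij}\frac{|f_i-f_j|}{\rho},\qquad A(f)=\sum_e\frac{w_e}{\ell_e}|\xi_e\times(f_j-f_i)|^2,$$
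$$D(f;U)=\rho^{-5}\int_U\int_{|z|\le40\rho}|f(xe^z)-f(x)|^2\,dz\,dx,\qquad\|f\|_D^2=D(f;\mathbb S^3)+\|f\|_{L^2}^2 .$$
The triangle inequality, averaged over an intermediate point, shows that $D$ controls the corresponding integrals with respect to $\nu$ and $\nu'$. In particular, $A(f)\lesssim\|f\|_D^2$.

**Lemma 4.1** (Coercivity and compactness). *We have $\|f\|_D^2\lesssim A(f)+\|f\|_{L^2}^2$. If $\rho\to0$ and $\|f\|_D$ stays bounded, then a subsequence converges in $L^2$ to some $F\in H^1$. For smooth $h$,*
$$A(f,h)\to A_\infty(F,h):=\int\operatorname*{avg}_{\xi\in\mathbb S^2}\langle\xi\times\partial_\xi F,\xi\times\partial_\xi h\rangle\,dx,$$
*and $\liminf A(f)\ge A_\infty(F)$. The compactness statement also holds locally, modulo constants, after blowing up at scales $r\gg\rho$.*

*Proof.* By a partition of unity, it suffices to prove the inequality for $f$ supported in a ball of small fixed radius $r_0$. In coordinates, Lemma 3.3(3) gives
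$$A(f)\ge c\rho^{-5}\iint_{1.2\rho\le|z|\le1.8\rho}|\hat z\times(f(x+z)-f(x))|^2-(Cr_0^2+o(1))D(f;\mathbb S^3),$$
where $\hat z=z/|z|$. The symbol of the first term is a multiple of
$$\rho^{-5}\int(1-\cos\zeta\cdot z)(I-\hat z\otimes\hat z)\,dz\gtrsim\min(|\zeta|^2,\rho^{-2})\,I.$$
Plancherel's theorem proves the inequality.

As in [8], compactness follows from
$$\|\nabla\bar f\|_{L^2}^2+\rho^{-2}\|f-\bar f\|_{L^2}^2\lesssim D(f;\mathbb S^3)$$
and its local version. To identify the limit of $A(f,h)$, use Lemma 3.3(3) and move the difference operator from $f$ onto $h$. Lower semicontinuity follows from $A(f)\ge2A(f,h)-A(h)$. ∎

Suppose now that $\|f\|_*\lesssim\delta$. Let $\mu_f$ consist of the masses $w_e|y_i-y_j|$, placed at the midpoints $y_e$ of the moved edges. Expand its total mass in the displacements $v_i=y_i-x_i$.

By Lemma 3.3(1), the linear term equals $\sum m_i\langle x_i,v_i\rangle=-\frac12\sum m_i|v_i|^2$, where $m_i=\frac12\sum_jw_{ij}\ell_{ij}$. Let $u_i=x_if_i$, and let $P_e$ be the projection of $\mathbb R^4$ orthogonal to $x_j-x_i$. Then
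$$|\mu_f|=|\mu_0|+\tfrac12H(f)+\sum_eO(\delta^3w_e\ell_e),\qquad H(f)=\sum_e\frac{w_e}{\ell_e}|P_e(u_j-u_i)|^2-\sum_im_i|u_i|^2,\tag{4.1}$$
$$H(f)=A(f)+\sum_eO\big((\delta\|f\|_\infty+\delta^3)w_e\ell_e\big).\tag{4.2}$$
Each remainder depends only on the values of $f$ at the ends of $e$.

**Lemma 4.2** (Stability modulo Möbius transformations). *Let $\|f\|_*\lesssim\delta$. Suppose that the $L^2$-projection of $u$ onto the conformal vector fields is $O(\delta^2)$, and that $Q(\mu_f)\le c_0+O(\delta^3)$. Then $\|f\|_D\lesssim\delta^{3/2}$.*

*Proof.* Let $Y$ run through an orthonormal basis of the spherical harmonics of degree $2$. Since all $c_l$ are positive, (4.1) gives
$$c_0H(f)+c_2\sum_Y\Big|\int Y\,d\mu_f\Big|^2\lesssim\delta^3 .$$
If the claim fails, divide by $\|f\|_D^2$ and apply Lemma 4.1. The limit field $u$ is orthogonal to the conformal fields. It is nonzero, because $H(f)\ge c\|f\|_D^2-C\|f\|_{L^2}^2$.

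The normalized moments converge to
$$\int\big(\nabla Y\cdot u+\tfrac13Y\operatorname{div}u\big)=-\tfrac23\int Y\operatorname{div}u.$$
The lower limit of the normalized $H(f)$ is at least
$$H_\infty(u)=\int\operatorname*{avg}_\xi\big(|\nabla_\xi u|^2-\langle\nabla_\xi u,\xi\rangle^2\big)-\tfrac23|u|^2=\frac1{15}\int4|\nabla u|^2-2(\operatorname{div}u)^2-8|u|^2 .$$
Here we used the fourth moments of $\xi$, and $\int\nabla_au_b\nabla_bu_a=\int(\operatorname{div}u)^2-2|u|^2$.

The form $H_\infty$ respects the Hodge decomposition. On divergence-free fields it is nonnegative, and it vanishes only on Killing fields. On the gradient of a normalized eigenfunction with eigenvalue $\lambda=l(l+2)$, it equals $\frac2{15}\lambda(\lambda-8)$.

The Killing fields and the gradients with $l=1$ are conformal, so they do not occur in $u$. Hence $H_\infty(u)=0$, the field $u$ is a gradient with $l=2$, and its moments vanish. This forces $u=0$, a contradiction. ∎

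We also need control of every single edge. We obtain it by a compactness argument in the manner of Avellaneda and Lin [1].

**Lemma 4.3** (Gradient bound for almost minimizers). *Fix $\alpha>0$. Suppose that $A(f)\le A(f+h)+\varepsilon^2|\{h\ne0\}|$ for all $h:X\to\mathbb R^3$. If $\rho$ is small, then on every net edge*
$$|f_i-f_j|^2\le\rho^{2-\alpha}(\varepsilon^2+\|f\|_D^2).$$

*Proof.* Fix a centre and put $\Theta(r)=r^{-3}D(f;B_r)$. We claim that there is a constant $C_*$ such that, for each $\vartheta\in(0,\frac1{10})$ and all sufficiently small $\rho$,
$$\Theta(\vartheta r)\le C_*\Theta(r)\quad\text{whenever}\quad\Lambda\rho\le r\le1/\Lambda\ \text{ and }\ \Theta(r)\ge\Lambda\varepsilon^2 .$$

Consider any sequence of such balls with $\rho\to0$. Rescale them to the unit ball, and normalize so that $\Theta(r)=1$. Testing the hypothesis with multiples of $h$ gives $|A(f,h)|^2\le o(1)A(h)$ for $h$ supported in that ball.

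By Lemma 4.1, a subsequence converges modulo constants to a solution $F$ of the elliptic system $2\Delta F=\nabla\operatorname{div}F$. Thus $|\nabla F|\le C$ on $B_{1/2}$, and we may assume $F(0)=0$. For a cutoff $\chi$ between $B_\vartheta$ and $B_{2\vartheta}$,
$$A(\chi f)\le A(f,\chi^2f)+C\vartheta^{-2}\int_{B_{3\vartheta}}|f|^2\le C\vartheta^3+o(1).$$
The coercivity in Lemma 4.1 now proves the claim.

Choose $\vartheta$ with $C_*\le\vartheta^{-\alpha/2}$, and iterate from $r=1/\Lambda$ down to $r\asymp\Lambda\rho$. When $\Theta(r)<\Lambda\varepsilon^2$, use $\Theta(\vartheta r)\le\vartheta^{-3}\Theta(r)$ instead. At the last scale we obtain $\Theta\prec\rho^{-\alpha/2}(\varepsilon^2+\|f\|_D^2)$. There we also have $|f_i-f_j|^2\prec\rho^2\Theta$ for the edges at the centre. ∎

## 5. Admissible knots

### 5.1. The model knot

Choose an embedded polygon $\mathcal B$ of type $\mathcal K$, made of net edges, in the hemisphere opposite to the loop. Choose a path of net edges from $\mathcal B$ to $a_0$ that visits every node and uses each edge at most three times. Insert into it $\lceil mw_e/4\rceil$ consecutive round trips along each net edge $e$, and $K/4$ along each leg. Call the result the *core*.

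The closed *walk* runs around $\mathcal B$, along the core, around the loop, and back along the core. It traverses an edge $n_e$ times, where
$$n_e=mw_e+O(1)\lesssim k\ \text{ on net edges},\qquad n_e=K\ \text{ on legs},\qquad n_e=1\ \text{ on the loop}.$$

A *strand* at a vertex is a pair of consecutive steps through that vertex. It is a *hairpin* if both steps use the same edge, and a *corner* otherwise. Each node has $\prec1$ corners. Two strands at a vertex form a *linked pair* if they share no edge and at least one is a hairpin. We make one exception: the corner of the loop at a gate belongs to no linked pair.

Move the core to an embedded arc within distance $\rho^5$ of $\mathcal N$ that meets $\mathcal B$ only at its initial point. Near each vertex, wind its hairpins around the other passages, so that the two members of each linked pair will wind around each other at least $\rho^{-10}$ times. Move the vertices of the loop from the gates to their windows.

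Join $\mathcal B$ to this loop by a very thin band along the core, and round all corners. The result is the *model knot* $\gamma_0$. There are only polynomially many windings. We can therefore keep its curvature and inverse self-distance below $\rho^{-C}$, so that $E(\gamma_0)\le\rho^{-C}$.

The loop through the windows projects onto a convex horizontal polygon. It bounds a disc $\Delta$ that is a graph of slope $O(\beta)$ over this polygon. **This disc misses all legs.** Indeed, suppose that a gate was moved up; the other case is symmetric. The gate lies below $\Delta$. Its two inner legs descend with slope $\gtrsim1$, so they stay below $\Delta$. Its outer leg passes under the window, because $z_0>0$, and then leaves the vertical cylinder over the convex polygon for good.

By Lemma 3.2, the net edges also miss $\Delta$ away from $a_0$. Near $a_0$ we keep the windings off $\Delta$. So the loop and then the band can be retracted, and $\gamma_0\in\mathcal K$.

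### 5.2. The constraints

Let $\mathcal H$ be the open neighbourhood of $\mathcal N$ of radius $R=\sigma^3\rho$. A knot is *marked* if it is divided by marks into arcs, one for each step of the walk. It *follows the walk* if each mark is within $R$ of its vertex and each arc is within $R$ of its edge. Put $\Phi_f(x)=xe^{\bar f(x)}$.

**Definition 5.1.** A marked $C^{1,1}$-knot $\gamma$ is *admissible* if there are node positions $y_i=x_ie^{f_i}$ and gate positions $y_g$ such that the following hold.

* **(A1)** $\|f\|_*\le\delta$, and $|y_g-\Phi_f(x_g)|\le\delta^{1/2}\rho$ for every gate.
* **(A2)** Each mark is within $\tau$ of the position of its vertex. The length of each arc exceeds the distance between the positions of its vertices by at most $\tau$. For marks at gates, and for arcs ending at gates, $\tau$ is replaced by $\tau/\delta$.
* **(A3)** In the chart at $y_g$, the arcs along the $l$-th leg lie in $L_gC_l(\omega)$, and the two arcs of the loop lie in $L_gT(\omega)$.
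* **(A4)** The knot $\Phi_f^{-1}\gamma$ is ambient isotopic to $\gamma_0$ in $\mathcal H$, through marked knots that follow the walk.

It is *strictly admissible* if (A1)–(A3) hold with all tolerances halved.

The model is admissible. Let $E_0\le\rho^{-C}$ be the infimum of $E$ over admissible knots. An *almost minimizer* is an admissible knot with $E\le E_0+\Lambda$.

Conditions (A1) and (A2) keep $\Phi_f^{-1}\gamma$ within distance $\prec\delta^{1/2}\rho\ll R$ of the walk. Hence (A4) persists under isotopies of $\gamma$, and under continuous changes of $f$ and of the marks, that respect a bound of this kind. We use this without further comment.

**Lemma 5.2** (Topology of admissible knots). *Let $\gamma$ be admissible.*

1. *The knot $\gamma$ belongs to $\mathcal K$. If a ball in $\Phi_f(\mathcal H)$ meets $\gamma$ in a single arc, then that arc is unknotted.*
2. *The two strands of each linked pair come within distance $O(\rho^5)$ of each other.*

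*Proof.* (1) It suffices to consider $\gamma_0$. Re-embed the handlebody $\mathcal H$ by changing crossings between its handles along $\mathcal B$, away from $\Delta$, until $\mathcal B$ is unknotted. The image of $\gamma_0$ is then the unknot. A knotted arc in a ball would survive as a connected summand, which is impossible.

(2) Consider the Gauss map $(x-y)/|x-y|$ on the product of the two strands. For every knot that follows the walk, its boundary values lie within $o(1)$ of eight fixed great circles. Its degree over a fixed cap avoiding these circles is therefore the same as for $\gamma_0$. Hence $\iint|x-y|^{-2}\gtrsim\rho^{-10}$. Both strands have length less than $1$, and the claim follows. ∎

**Lemma 5.3** (Almost constant potential). *Suppose that (A1) and (A2) hold up to constant factors; in (A2) powers of $\Lambda$ are also allowed. Then $\mathscr L(\gamma\cap B_r)\prec mr^3$ for $r\ge\rho$, and $m^{-2}Q(\gamma)=Q(\mu_f)+O(\delta^3)$. The potential $V=m^{-1}\int G(\cdot,y)\,d\gamma(y)$ satisfies*
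$$|V-c_0|\lesssim(\delta\|f\|_D)^{1/2}+\delta^3,\qquad|\nabla V|\prec\delta .$$

*Proof.* The measure $\gamma/m$ differs from $\mu_f$ by moving mass over distances $\prec\rho$, and by mass errors $\prec\delta^4\rho^3$ per node.

Use Lemma 3.3(2), and account for the changes of edge lengths and for the Jacobian of $\Phi_f$. This shows that $\gamma/m$ arises from a density $1+h$ by moving mass over distances $\prec\rho$, where $h=h_1+O(\delta^3)$, $|h_1|\lesssim\delta$ and $\|h_1\|_{L^2}\lesssim\|f\|_D$.

Now use $\|G\|_{L^{4/3}}\lesssim1$, $\|\nabla G\|_{L^1}\lesssim\Lambda$ and $\|\nabla^2G\|_{L^1}\lesssim\rho^{-1/2}$. ∎

### 5.3. The junctions hold

Cut the strands at a vertex, so that each becomes an arc $\Gamma_s$ with endpoints $a_s,b_s$ out along its edges. For a point $p$, define
$$\operatorname{ex}(\Gamma_s,p)=\mathscr L(\Gamma_s)-|a_s-p|-|b_s-p|+3\operatorname{dist}(p,\Gamma_s)\ \ge\ \operatorname{dist}(p,\Gamma_s).$$

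We call the nearly coincident points of Lemma 5.2(2) *contact points*. At a node they are within distance $\prec\tau$ of $y_i$, since (A2) confines the arcs to thin ellipsoids with a focus at $y_i$. At a gate they are within $O(\omega L_g)$ of $y_g$, by (A3).

**Lemma 5.4** (Junction inequality). *In each of the following two cases, there is a point $p$ in the convex hull of the contact points such that*
$$\sum_s\big(\mathscr L(\Gamma_s)-|a_s-p|-|b_s-p|\big)\ge c\sum_s\operatorname{ex}(\Gamma_s,p)-\rho^{5/2}.$$

1. *The sum runs over all strands at a node, cut in the middle halves of the edges. Then $c\succ1$.*
2. *The sum runs over the hairpins at a gate, cut at distance $\gg L_g$ and in directions $o(1)$-close to those of the legs. Then $c\gtrsim1$.*

*Proof.* We work in a chart. The term $\rho^{5/2}$ covers the resulting errors and the gaps $O(\rho^5)$ at the contacts, so we omit both.

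*Hairpins.* Let there be $n$ hairpins, and let $u_s$ be the direction of the edge of the $s$-th one. No edge carries more than $2n/5$ of them.

Let $\epsilon$ bound both $|n^{-1}\sum u_s|$ and the deviation from $u_s$ of the directions from $p$ to $a_s$ and $b_s$. By Lemmas 3.2 and 3.3, we may take $\epsilon\prec\delta^{1/2}$ at a node and $\epsilon=o(1)$ at a gate.

For hairpins $s,t$ on different edges, let $z_{st}=z_{ts}$ be their contact point, and put $F_{st}=2(u_s-u_t)/n$. Let $z_s$ be a median of the points $z_{st}$ in their order along $\Gamma_s$. Let $p$ be the mean of the points $z_s$.

Consider the half of $\Gamma_s$ from $a_s$ to $z_s$, and put $u'=(a_s-p)/|a_s-p|$. After the first $l\le n/2$ contacts $t_1,\dots,t_l$, define
$$v_l=u'-\sum_{i\le l}F_{st_i}=\Big(1-\frac{2l}n\Big)u'+\frac2n\sum_{i\le l}u_{t_i}+\frac{2l}n(u'-u_s).$$
The first two terms form a convex combination of unit vectors. No edge has weight above $\max(1-2l/n,4/5)$ in this combination. Hence $|v_l|\le1-c_1l/n$, where $c_1\gtrsim\sigma^2$ at a node and $c_1\gtrsim1$ at a gate.

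Test the chord from $a_s$ to the first contact against $u'$, and the chord after the $l$-th contact against $v_l$. Summation by parts shows that this half of $\Gamma_s$ has length at least
$$|a_s-p|-\langle u',z_s-p\rangle-\sum_t\langle F_{st},z_{st}-z_s\rangle+\frac{c_1}n\sum_t|z_{st}-z_s|,$$
where $t$ runs over its contacts.

Now sum over both halves and over $s$. The terms $\langle F_{st},z_{st}-p\rangle$ cancel by antisymmetry. Since $\sum_tF_{st}=2u_s+O(\epsilon)$, the remaining linear terms are at least $-C\epsilon\sum|z_s-p|$.

The last terms add up to $\gtrsim c_1\sum|z_s-p|$. Indeed, $|z_{st}-z_s|+|z_{ts}-z_t|\ge|z_s-z_t|$, and two hairpins on the same edge can be compared through the hairpins on other edges. As $\epsilon\ll c_1$, this proves the inequality for the hairpins.

*Corners.* Let $\Gamma$ be a corner at a node, with endpoints $a,b$. Let $v$ be the sum of the unit vectors from $p$ to $a$ and $b$, so that $|v|\gtrsim\sigma$.

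Some edge within angle $1/10$ of $-v$ carries $\succ k$ hairpins. Choose among them the one with least excess $\epsilon'$. Then $\epsilon'\prec k^{-1}\sum\operatorname{ex}(\Gamma_s,p)$, the sum being over hairpins.

Its contact point $z$ with $\Gamma$ satisfies $|a'-z|+|z-p|\le|a'-p|+\epsilon'$ for one of its endpoints $a'$. Therefore
$$\mathscr L(\Gamma)-|a-p|-|b-p|\ge-\langle v,z-p\rangle\ge|v|\big(\tfrac12|z-p|-\epsilon'\big).$$
There are $\prec1$ corners, so the terms $\epsilon'$ are absorbed by the gain from the hairpins. ∎

## 6. Conical substitution

We adapt the cone comparison of minimal surface theory. The part being replaced is kept as a tiny copy at the apex.

Let $\rho^3\le r\prec\rho$. A *bundle of scale $r$* consists of $n\le\rho^{-1}$ disjoint subarcs of a knot that, in a chart, run from one end of a segment of length $r$ to the other. We require that they do so within distance $o(r)$ of this *axis*, and that their lengths exceed their chords by $o(r)$ in total.

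**Lemma 6.1** (Good cuts). *Let $E(\gamma)\le\rho^{-C}$ and $\mathscr L(\gamma)\le\rho^{-C}$. For every bundle there are $d=\rho^{C'}$ and a plane orthogonal to the middle third of the axis with the following properties.*

1. *Each arc crosses the plane exactly once, at a point $a_s$. Its tangent there is within angle $1/10$ of the axis.*
2. *For all $t>0$, the part of the bundle within distance $t$ of the plane has length $\lesssim nt$.*
3. *If $t$ is arclength from $a_s$, then $\gamma\cap B_d(a_s)$ lies in $\{|t|\le2d\}$, and $\int_{|t|\le2d}|\gamma'(t)-\gamma'(0)|^2t^{-2}dt\le\rho/d$.*

*Proof.* The points where the tangent deviates from the axis by more than $1/10$ have total length $o(r)$. So (1) fails only for a set of levels of measure $o(r)$. By the Hardy–Littlewood maximal inequality, (2) holds for nine tenths of the levels.

By (F1) and Markov's inequality, outside a set of length $\rho^4$ the inner integrals of both $E$ and $\lfloor\gamma'\rfloor^2_{1/2,2}$ are at most $\rho^{-C_1}$. At such a point, the second bound gives $\gamma(t)=a_s+t\gamma'(0)+o(t)$ for $|t|\le\rho^{C_1+1}$. The first bound then keeps the rest of the knot at distance at least $\rho^{C_1+2}$. This proves (3). ∎

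**Lemma 6.2** (Reconnection). *Apply Möbius maps $\psi_-$ and $\psi_+$ to the two halves of a bundle that has been cut in this way. Assume that*

* *$D\psi_\pm=\lambda_\pm(I+o(1))$ near the bundle, with $\lambda_\pm\in[\rho^{10},1]$;*
* *the vectors $\psi_+(a_s)-\psi_-(a_s)$ have length $\asymp r$ and make angles $o(1)$ with the axis.*

*Let $\rho\le\kappa=o(1/n)$. Then the halves can be rejoined, in $C^{1,1}$, by disjoint arcs of lengths at most $|\psi_+(a_s)-\psi_-(a_s)|+Cn^2\kappa^2r$. The integral of $j$ over the pairs in the rejoined bundle that do not lie in one and the same half is $\lesssim n^2\Lambda/\kappa$.*

*For $n=1$ we may take $\kappa=0$. The extra length is then $O(d)$, and the integral is $\lesssim\Lambda$.*

*Proof.* Fix a unit vector $b$ in the cutting plane. Number the arcs so that $\langle a_s,b\rangle$ is nondecreasing. For $0\le t\le1$, put
$$\Gamma_s(t)=(1-t)\psi_-(a_s)+t\psi_+(a_s)+\kappa r\,t(1-t)\,s\,b .$$
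These arcs are almost parallel to the axis and have the asserted lengths. By the choice of numbering, for $s\neq s'$,
$$|\Gamma_s(t)-\Gamma_{s'}(t')|\gtrsim r|t-t'|+\rho^{10}d+\kappa r\,t(1-t).$$
Since $j\le2|x-y|^{-2}$, each pair of new arcs contributes $\lesssim\Lambda/\kappa$.

Bend the ends of each arc within distance $\lambda_\pm d/10$ so that the tangents match. Each new arc then has self-interaction $\lesssim\Lambda$.

It remains to bound the interaction of a new arc with one of the halves. Rescale so that $\lambda_\pm=1$. Points at depths $t$ and $t'$ on opposite sides of the cut are at distance $\gtrsim t+t'$. By (2) and (3), the pairs that do not both lie in $B_d(a_s)$ contribute
$$\lesssim n\iint(t+t'+d)^{-2}\,dt\,dt'\lesssim n\Lambda.$$

Inside $B_d(a_s)$, bound $1-\cos\theta$ by the squared deviations of the two tangents from the chord. By (3), these pairs contribute at most a constant times
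$$\int_0^{2d}\!\!\int_0^{2d}\frac{|\gamma'(-t)-\gamma'(0)|^2+(t+t')/d}{(t+t')^2}\,dt'\,dt\lesssim1 .\qquad∎$$

The cuts around a vertex enclose a *piece* of the knot. *Conical substitution* at that vertex consists of three operations:

1. Shrink the piece about the position of the vertex, by the factor $\rho^{10}$ in the chart.
2. If desired, move it by a left translation.
3. Reconnect it by Lemma 6.2.

At a gate there are two pieces. The hairpins are shrunk about $y_g$, and the corner of the loop is shrunk about the window.

This operation is an isotopy. To see this, first shrink and translate gradually, joining the cut points by straight segments, and then increase $\kappa$ from $0$. Different edges stay apart by Lemma 3.2(2). The two pieces at a gate stay apart because the sets in (A3) are star-shaped and disjoint.

By (F4), the integral of $j$ over each piece does not change, and the discarded interactions are nonnegative. So only the new interactions need to be estimated.

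## 7. The constraints are inactive

### 7.1. The net

**Proposition 7.1** (Improvement on the net). *Let $\gamma$ be an almost minimizer. There is a Möbius map $\psi=\mathrm{id}+O(\delta)$ such that $\psi\gamma$ satisfies (A4), and satisfies (A1) and (A2) with all tolerances multiplied by $o(1)$. Its gates are at the points $\psi(y_g)$.*

*Moreover, $\gamma$ itself, with its original $f$, satisfies the gate conditions in (A1) and (A2) with bounds $\prec\delta\rho$ and $\prec\tau$, respectively.*

*Proof.* We proceed in five steps.

*Step 1. A comparison inequality.* Let $\psi$ be the time-one flow of minus the conformal part of $u$, and replace $\gamma$ by $\psi\gamma$. The constraints still hold up to constant factors, and (A3) holds with $2\omega$.

Since $k\tau=\delta\rho$, the arcs along the middle half of each edge form a bundle. Cut all these bundles by Lemma 6.1, and move each $y_i$ to the point given by Lemma 5.4. The resulting $f$ satisfies $\|f\|_*\lesssim\delta$, and its conformal part is $O(\delta^2)$.

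Define the *defect* of a vertex $i$ as
$$\sum_s\operatorname{ex}(\Gamma_s,y_i)+\sum_a\big(|y_i-a|+|a-y_j|-|y_i-y_j|\big).$$
The first sum runs over its strands, and the second over the cut points $a$ on its edges $ij$. Let $B$ be the set of vertices whose defect exceeds $\tau/\Lambda$.

Let $y^*$ be any system of positions satisfying (A1), and let $S$ be the set of vertices where $y^*\ne y$. Perform conical substitution, with target positions $y^*$, at the vertices of $B\cup S$, at all gates, and at all neighbours of these vertices. The resulting knot $\gamma^*$ is admissible, because all untouched vertices have small defect. Hence $E(\gamma)\le E(\gamma^*)+\Lambda$.

Take $\kappa=\rho^{1/3}$. For each substituted vertex, the new contributions to the last two terms of (2.1) are as follows.

* Interactions within bundles are $\prec k^2/\kappa$, by Lemma 6.2.
* Interactions between different edges at the vertex are $\prec k^2$, because these edges diverge at angles at least $\sigma$. At gates we also use the separation in (A3).
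* All other terms are $\prec m\rho^{1/2}$ per unit length, by the density bound in Lemma 5.3. They therefore total $\prec k^2\rho^{-1/2}=\rho^{-0.58}$.

Consequently,
$$Q(\gamma)-Q(\gamma^*)\le\rho^{-0.6}(1+\#B+\#S).\tag{7.1}$$

On the other hand, $Q(\gamma)-Q(\gamma^*)=m\int W\,d(\gamma-\gamma^*)$, where $W\ge1$ is the sum of the two potentials of Lemma 5.3. The function $W$ varies by $\prec\rho$ on each edge, and each new arc is at most $\rho^{3/2}$ longer than the corresponding segment.

Apply Lemma 5.4 at each substituted node. At the gates, use instead that every strand passes within $O(L_g)$ of $y_g$. Since $m\tau=\rho^{-0.99}$, comparison with (7.1) gives
$$\rho^{-0.9}\#B+m\sum_{e=ij}n_e\big(W(y_e)|y_i-y_j|-W(y_e^*)|y_i^*-y_j^*|\big)\le2\rho^{-0.6}(1+\#S).\tag{7.2}$$

*Step 2. The displacement is small on average.* Take for $y^*$ the original positions of the vertices of $\mathcal N$. Then $\#B+\#S\prec\rho^{-3}$, whereas $m^2=\rho^{-4.08}$. So (7.1) and Lemma 5.3 give $Q(\mu_f)\le c_0+O(\delta^3)$. By Lemma 4.2,
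$$\|f\|_D\lesssim\delta^{3/2}.$$

*Step 3. The displacement is small everywhere.* In the spirit of Ekeland's variational principle, let $f^*$ minimize
$$h\mapsto A(h)+\delta^{2.1}|\{h\ne f\}|.$$
Then $A(f^*)\le A(f)\lesssim\delta^3$, and $f^*-f$ is supported on a set of measure $O(\delta^{0.9})$.

It follows that $\|f^*-f\|_D^2\lesssim A(f^*-f)\lesssim\delta^3$. Otherwise Lemma 4.1 would produce a nonzero $L^2$-limit of functions whose supports have measure tending to zero.

Lemma 4.3 applies to $f^*$, with $\varepsilon^2=\delta^{2.1}$ and $\alpha=10^{-4}$. It gives $|f_i^*-f_j^*|=o(\delta\rho)$ on every net edge. Interpolating between the Lipschitz bound and the $L^2$-bound yields
$$\|f\|_\infty+\|f^*\|_\infty\lesssim\delta^{6/5}.$$
In particular, $\|f^*\|_*=o(\delta)$.

Suppose that $f^*$ differs from $f$ at $n\ge1$ nodes. Use (7.2) with the node positions given by $f^*$, and with $y_g^*=\Phi_{f^*}(x_g)$. Lemma 5.3 gives $W=2c_0+O(\delta^{5/4})$ and $|\nabla W|\prec\delta$. Only the edges at moved vertices contribute. By (4.1) and (4.2), the second term in (7.2) is therefore at least
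$$c_0m^2\big(A(f)-A(f^*)\big)-\Lambda^Cm^2\rho^3\delta^{2.2}n.$$
The error includes the rounding of the multiplicities, and the legs and sides of the loop.

By the definition of $f^*$, we have $A(f)-A(f^*)\succ\delta^{2.1}\rho^3n$. Since $m^2\rho^3\delta^{2.1}>\rho^{-1}$, this contradicts (7.2). Hence $f=f^*$.

*Step 4. The gates are in place.* Apply (7.2), moving only the gates, to $y_g^*=\Phi_f(x_g)$. It shows that the weighted length of the legs and the loop at $y$ exceeds its value at $y^*$ by at most $\rho^{1.4}$.

In a chart, this length is a convex function of the gate positions. Its Hessian is $\succ\rho^{-1}$, because each gate has three non-parallel legs. Its gradient at $y^*$ is $\prec\delta$, by Lemma 3.2(1). Thus $|y_g-y_g^*|\prec\delta\rho$.

*Step 5. There are no large defects.* We may now take $y^*=y$, and (7.2) gives $B=\emptyset$. Mark each strand at a point nearest to the position of its vertex. Then (A2) holds with $2\tau/\Lambda$ for all marks and arcs.

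Finally, return to the original knot by $\psi^{-1}$. Keep its original marks at the nodes, and use the new marks at the gates. The node positions and the marks at the nodes were changed only by $\prec\tau$, and $\psi$ is $O(\delta)$-close to the identity in $C^1$. This gives the last assertion. ∎

### 7.2. The gates

**Proposition 7.2** (The gates hold). *Let $\gamma$ be an almost minimizer. Each $y_g$ can be moved by $O(L_g)$ so that (A3) holds with $o(1)$ in place of $\omega$.*

*Proof.* Fix a gate and work in its chart. Write $L=L_g$ and $q=Lq_0$. Let $\Gamma$ be the union of the $3K+2$ arcs that end at the gate. Their marks at the gate may be taken within $O(L)$ of the origin.

By Lemmas 3.2 and 5.3, the potential $V_0(x)=\int_{\gamma\setminus\Gamma}|x-y|^{-2}\,dy$ satisfies
$$V_0=(1+o(1))m,\qquad|\nabla V_0|\prec m\qquad\text{on }B_{3R}.$$
Suppose that subarcs in this ball are replaced by others with the same endpoints. By (F4), the energy changes by twice the change of $\int V_0\,ds$, plus the change of $\iint_{\Gamma\times\Gamma}j$.

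The last assertion of Proposition 7.1 ensures that all replacements below respect (A1) and (A2).

*Step 1. Straightness down to the scale $K^4L$.* Let $r$ run through the values $R,R/4,R/16,\dots$ for as long as $r\ge K^4L$. We show inductively that the portions of $\Gamma$ at axial distance between $r$ and $2r$ form four or five bundles: one on each leg, and one on each side of the loop. We also show that the directions of their cut points $a_s$ differ from the directions of the corresponding edges of $\mathcal N$ by at most
$$\Lambda^C\delta+C(KL/r)^{1/2}+C(K^3\Lambda)^{1/2}(mr)^{-1/3}=o(1/K).\tag{7.3}$$
For $r=R$ this follows from Proposition 7.1.

Assume the statement at scale $r$, and perform conical substitution at these cuts with $\kappa=(mr)^{-1/3}$. The result satisfies (A3), so it is admissible.

The angles between the bundles are bounded below, and $\mathscr L(\Gamma\cap B_t)\lesssim Kt$ for $t\ge r$, by the preceding steps of the induction. So the new interactions within $\Gamma$ are $\lesssim K^2\Lambda/\kappa$. The variation of $V_0$ contributes $\prec mr^2\ll(mr)^{1/3}$.

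Let $\mathscr L_r$ be the total length from the marks to the cuts. Put $o_s=0$ for the arcs on the legs, and $o_s=q$ for the two arcs of the loop. Almost minimality gives
$$\mathscr L_r-\sum_s|a_s-o_s|\lesssim K^3\Lambda\,(mr)^{1/3}/m .\tag{7.4}$$

These subarcs therefore exceed their chords by $O(KL+K^3\Lambda(mr)^{1/3}/m)=o(r)$ in total. This provides the bundles at scale $r/4$. The directions change by at most a constant times the square root of this excess divided by $r$. Summing the resulting geometric series gives (7.3).

*Step 2. The hairpins form a Y.* At the last scale, $r\asymp K^4L$ and $mr\asymp K^5/\beta$. The right-hand side of (7.4) is then
$$\lesssim K^{11/3}\Lambda\beta^{2/3}L=o(L).$$

The loop passes within $O(L)$ of $q$, and its two cut points lie in almost opposite directions. So it contributes at least $-o(L)$ to the left-hand side of (7.4).

Let $p$ be the point given by Lemma 5.4(2); it satisfies $|p|\lesssim\omega L$. By (7.3) and Lemma 3.2(1), the unit vectors $a_s/|a_s|$ on the legs have sum $o(1)$. Hence $\sum|a_s-p|\ge\sum|a_s|-o(L)$. Lemma 5.4 now yields
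$$\sum_{\text{hairpins}}\operatorname{ex}(\Gamma_s,p)=o(L).$$

Move the origin to $p$, and let $q$ now denote the new window. Together with Step 1, the last estimate shows that the arcs on the legs lie in $LC_l(o(1))$. Their length in $B_t$ is $\lesssim Kt$ for all $t\ge L$. After scaling by $1/L$ and dividing by $K$, their arclength measure converges to that of $Y_1\cup Y_2\cup Y_3$.

The loop lies in $LT(C\omega)\subset LT(\sqrt\omega)$. On the latter set, the potential $U$ of the arcs on the legs satisfies
$$U\lesssim\frac K{L+|x|},\qquad|\nabla U|\lesssim\frac K{(L+|x|)^2}.\tag{7.5}$$

*Step 3. The loop lies at the bottom of the well.* Cut only the loop, at points $a,b$ at a scale $r\asymp\rho^{3/2}$. At this scale the left-hand side of (7.3) is $o(\beta)$. Shrink the enclosed piece to $q$, using $\kappa=0$. The result is admissible, with $p$ as the position of the gate.

The self-interaction of the loop increases by $O(\Lambda)=o(K)$, and the variation of $V_0$ contributes $o(1)$. Almost minimality therefore gives
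$$\int_{\text{old arc}}(V_0(0)+U)\,ds\le\int_{[a,q]\cup[q,b]}(V_0(0)+U)\,ds+o(K).\tag{7.6}$$

Let $z$ be a point where the old arc crosses the plane $\{x_2=0\}$. Let $\epsilon\ge0$ be the amount by which its length exceeds $|a-z|+|z-b|$. By convexity and (3.2),
$$|a-z|+|z-b|-|a-q|-|q-b|\ge\beta_g\langle\mathbf v,z-q\rangle-o(\beta L),\tag{7.7}$$
where $\mathbf v=\mathbf e_1\sin\varphi+\mathbf e_3\cos\varphi$.

At each level $x_2=t$, the old arc has a point within $C(\sqrt{\epsilon|t|}+\epsilon)$ of the broken line $azb$. By (7.5),
$$\int_{\text{old arc}}U\,ds\ge\int_{azb}U\,dx_2-CK\big(\sqrt{\epsilon/L}+\epsilon/L\big)\ge\int_{azb}U\,dx_2-\tfrac14m\epsilon-o(K).$$
The last inequality uses $mL\asymp K/\beta$.

The broken lines $azb$ and $aqb$ have slopes $O(\beta)$, so replacing $ds$ by $dx_2$ on them costs $O(K\Lambda\beta^2)$. They are also within $O(L)$ of each other. By (7.5), the levels $|x_2|\ge tL$ contribute only $O(K/t)$ to the difference of their potential integrals. On the remaining levels we may pass to the limit by Step 2, and use (3.1).

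Combine this with (7.6), (7.7) and $m\beta_gL=\pi K$. We obtain
$$\tfrac12m\epsilon+\pi K\big(\Psi(z/L)-\Psi(u_0,z_0)\big)\le o(K).$$
By the choice of $\omega$, it follows that $z=q+o(L)$ and $\epsilon=o(L)$. Thus the loop lies in $LT(o(1))$ between $a$ and $b$. Beyond these points, the same follows from Step 1 and (A2). ∎

The map $\psi$ of Proposition 7.1 changes the frames and scales in (A3) only by $O(\delta)$. The two propositions therefore give the following.

**Corollary 7.3** (Almost minimizers are interior). *Every almost minimizer is mapped to a strictly admissible knot by an orientation-preserving Möbius transformation.*

## 8. Locally minimizing knots

Minimizing sequences converge only weakly in $W^{3/2,2}$. The next lemma is a variant of the compactness argument in [4]. We state it in $\mathbb R^3$.

**Lemma 8.1** (Small isotopies). *Let $\eta_n$ be $C^1$-knots of constant speed and bounded energy that converge uniformly to a knot $\gamma$. Let $\varepsilon>0$, and let $\Pi$ be a sufficiently fine inscribed polygon of $\gamma$ with equally spaced parameters.*

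*For large $n$, there are finitely many disjoint convex bodies of diameter less than $\varepsilon$, each meeting $\eta_n$ in one arc. After these arcs are replaced by their chords, $\eta_n$ is isotopic to $\Pi$ by an isotopy that moves points by less than $\varepsilon$.*

*No arcs need to be replaced if $\eta_n\to\gamma$ strongly in $W^{3/2,2}$. In that case it suffices that the speeds converge uniformly to a constant.*

*Proof.* We use the harmonic substitution of [4, Lemmas 6.2–6.5, and Steps 3–6 in the proof of Theorem 7.1]. Its analytic part uses neither symmetry nor primeness, and its smallness constants may be chosen freely.

For any $\vartheta>0$, it gives an arbitrarily small $r>0$ and, for large $n$, boundedly many arcs of length comparable to $r$ with the following properties.

* Each arc stays within $\vartheta r$ of its chord.
* Each arc lies between two parallel planes through its endpoints, and the adjacent arcs of length $3r/8$ lie outside this slab.
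* After the arcs are replaced by their chords, the knot is uniformly bilipschitz. Its arc-to-chord ratios are at most $1+\vartheta$ on arcs of length at most $r/4$.

For small $\vartheta$, thin cylinders between these planes are the required convex bodies, by (F1). If the convergence is strong, the bound on arc-to-chord ratios holds without any substitution, by [4, Lemma 5.1].

The substituted knot is piecewise $C^1$ with small corners. It is therefore isotopic to a very fine inscribed polygon, by a small isotopy. Delete every second vertex of this polygon, repeatedly.

As long as the mesh is much smaller than $r$, the bounds above show that the triangles cut off are thin and meet no other edges. So each deletion is an isotopy, and the displacements form a geometric series. When the mesh of $\Pi$ is reached, the vertices are arbitrarily close to those of $\Pi$ for large $n$. ∎

*Proof of Theorem 1.1.* Fix a small $\rho$.

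*Step 1. The limit curve.* By Corollary 7.3, there are strictly admissible knots $\gamma_n$ with $E(\gamma_n)\to E_0$. Parametrize them with constant speed. By (F1), a subsequence converges uniformly and in $W^{1,1}$ to a knot $\gamma$ with $E(\gamma)\le E_0$.

We may assume that the marks and the vertex positions converge too. Then $\gamma$ satisfies (A1)–(A3) with halved tolerances. We use stereographic projection from a point off $\gamma$ to pass between $\mathbb S^3$ and $\mathbb R^3$.

By Lemma 5.2(1), the arcs of $\gamma_n$ in Lemma 8.1 are unknotted. So $\gamma_n$ is joined to $\Pi$ by a small isotopy. This gives the following criterion.

> $(*)$ Let $\eta_n\to\gamma$ be $C^{1,1}$-knots as in Lemma 8.1, and suppose that the replaced arcs are unknotted. Then $\eta_n$ is admissible for large $n$.

Indeed, (A1)–(A3) follow from convergence in $W^{1,1}$. Condition (A4) follows by composing the small isotopies from $\eta_n$ and from $\gamma_n$ to $\Pi$.

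*Step 2. Criticality.* Let $h$ be a smooth vector field, and suppose that $E(\gamma+s_nh)<E_0$ for some sequence $s_n\to0$. By (F2), sufficiently fine mollifications $\eta_n$ of these curves satisfy $E(\eta_n)<E_0$ and converge strongly to $\gamma$. Their speeds converge uniformly, since $W^{1/2,2}$-functions have vanishing mean oscillation. By $(*)$ they are admissible for large $n$, a contradiction.

Hence $E(\gamma+sh)\ge E_0\ge E(\gamma)$ for small $|s|$. So $E(\gamma)=E_0$ and $\gamma$ is critical. By (F3) it is real analytic.

Applying $(*)$ to the constant sequence shows that $\gamma$ is admissible, and so $\gamma\in\mathcal K$. Its length in $\mathbb S^3$ is $(1+o(1))m$, and its chords have length at most $2$. Thus $E(\gamma)\gtrsim m^2>N$ for small $\rho$.

*Step 3. Local minimality.* Suppose that smooth knots $\eta_n\in\mathcal K$ converge uniformly to $\gamma$ and satisfy $E(\eta_n)<E_0$. By (F1), we may reparametrize them with constant speed and, after passing to a subsequence, retain the convergence.

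By Lemma 8.1, $\eta_n$ is the connected sum of $\Pi\in\mathcal K$ with the knots formed by the replaced arcs. Since knot genus is additive, these arcs are unknotted. So $(*)$ shows that $\eta_n$ is admissible, a contradiction. This proves (1).

*Step 4. The depth of the well.* Let $\eta_t$ be a $C^2$-continuous path of knots with $\eta_0=\gamma$ and $E(\eta_t)\le E_0+\Lambda$. Let $I$ be the set of those $t$ for which $\eta_t$ is a Möbius image of an admissible knot. By Corollary 7.3, that knot can be chosen strictly admissible. Hence $I$ is open.

The set $I$ is also closed. Let $t_n\in I$ converge, and let $\psi_n\eta_{t_n}$ be strictly admissible. If the Möbius maps $\psi_n$ diverged, a subsequence of these knots would converge in the Hausdorff sense to a point or a circle. This is impossible, since admissible knots are $O(\rho)$-dense in $\mathbb S^3$. So a subsequence of the $\psi_n$ converges, and the limit knot is admissible.

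Thus $I$ contains every $t$, and $E(\eta_t)\ge E_0$ along the whole path. For $\rho$ so small that $\Lambda>N$, this proves (2). ∎

Corollaries 1.2 and 1.3 follow by letting $N\to\infty$, since $E$ is Möbius invariant and round circles have energy $4$.
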